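\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{framed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}

\newcommand{\LOCAL}{\mathsf{LOCAL}}
\newcommand{\RandLOCAL}{\mathsf{RandLOCAL}}
\newcommand{\DetLOCAL}{\mathsf{DetLOCAL}}
\newcommand{\Det}{\mathsf{Det}}
\newcommand{\Rand}{\mathsf{Rand}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Top}{\operatorname{Top}}
\newcommand{\own}{\operatorname{own}}
\newcommand{\ID}{\operatorname{ID}}
\newcommand{\Ot}{\widetilde{O}}

\title{Derandomization in the $\LOCAL$ Model\\ Below the Network Decomposition Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chang, Kopelowitz, and Pettie proved that random bits can speed up a locally checkable problem in the $\LOCAL$ model by a factor of $\log n/\log\log n$. The best general limit on this speedup is $\Ot(\log^2 n)$. It comes from processing a network decomposition color by color, a method that costs $\log^{2-o(1)}n$ even if the decomposition is free. We go below this barrier.
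\begin{description}
\item[Random bits save at most a $\log^{3/2+o(1)}n$ factor.]
A $T$-round randomized algorithm that solves a locally checkable problem with high probability can be turned into a deterministic algorithm taking $(T+1)\log^{3/2+o(1)}n$ rounds. The degrees are arbitrary, and nothing is assumed about how the algorithm uses its random bits.
\item[Fast randomized algorithms give fast deterministic ones.]
As a black-box consequence, $\Delta$-coloring, $(\deg+1)$-list coloring, and polynomial-size instances of the Lov\'asz local lemma with a polynomial criterion are solvable deterministically in $\log^{3/2+o(1)}n$ rounds.
\end{description}
The algorithm never computes a network decomposition. It repeatedly overwrites the random bits near failures, and it uses a counting argument to identify in advance the places that later overwrites could damage.
\end{abstract}

\section{Introduction}

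How many rounds can random bits save in a distributed network? Chang, Kopelowitz, and Pettie~\cite{CKP} showed that, for constant $\Delta\ge55$, $\Delta$-coloring a tree takes $\Theta(\log n)$ rounds deterministically and $\Theta(\log\log n)$ rounds with randomization. Balliu, Brandt, Olivetti, and Suomela~\cite{BBOS} found the same ratio at higher complexities and asked how large the ratio can be. This paper gives a new upper bound on it.

We work in the $\LOCAL$ model. The vertices of a graph $G=(V,E)$ know a bound $n\ge|V|$ and exchange messages with their neighbors in synchronous rounds. Message size and local computation are unrestricted.
\begin{description}
\item[$\DetLOCAL$:] Vertices have distinct $O(\log n)$-bit IDs and must always produce a legal output.
\item[$\RandLOCAL$:] Each vertex also has a private random string, whose length is an arbitrary function of $n$. The output may be illegal with a small global probability.
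\end{description}
A derandomization has \emph{overhead} $f(n)$ if it turns $T\ge1$ randomized rounds into $T\cdot f(n)$ deterministic rounds. Table~\ref{tab} lists bounds for general locally checkable problems. Throughout, $\Ot(\cdot)$ hides $\poly(\log\log n)$ factors.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
 & {\bf Overhead} & {\bf Citation}\\\hline
Upper bounds & $2^{O(\sqrt{\log n})}$ & \cite{GHK,PS}\\
 & $O(\log^7 n)$ & \cite{RG}\\
 & $\Ot(\log^3 n)$ & \cite{GGHIR}\\
 & $\Ot(\log^2 n)$ & \cite{GG}\\
 & $\log^{3/2+o(1)}n$ & Theorem~\ref{thm:main}\\\hline
Lower bound & $\Omega(\log n/\log\log n)$ & \cite{CKP}\\\hline
\end{tabular}
\caption{The cost of removing randomness.}\label{tab}
\end{table}

\paragraph{Network Decomposition.}
The earlier upper bounds all use the method of Ghaffari, Harris, and Kuhn~\cite{GHK}. The graph is partitioned into clusters of diameter $D$, properly colored with $c$ colors. The color classes then fix their random bits in turn, by conditional expectations. This has overhead $cD$, plus the time to find the clusters. On some graphs $cD\ge\log^{2-o(1)}n$ for every decomposition~\cite{LS}. The $\Ot(\log^2n)$-round decomposition of Ghaffari and Grunau~\cite{GG} therefore essentially exhausts the method. Better bounds have relied on the structure of particular problems, such as MIS~\cite{GG} and maximal matching~\cite{BLS}.

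\paragraph{Derandomization by Counting.}
Chang, Kopelowitz, and Pettie~\cite{CKP} observed that an algorithm with error $2^{-n^2}$ can be derandomized for free, by a union bound over all instances. Brandt, Latypov, and Schneider~\cite{BLS} recently developed a refinement for maximal matching. Each ID receives a table of candidate random strings, and the vertices discard candidates that take part in failures. This works when the failure probability has a factor $1/\poly(n)$ \emph{for each vertex involved}. A general algorithm offers only one such factor, although a failure may involve polynomially many vertices.

\subsection{New Results}

\begin{theorem}\label{thm:main}
Let $\mathcal P$ be a problem that is locally checkable with radius $\rho\ge1$ and has inputs of $\poly(n)$ bits. If a $T$-round $\RandLOCAL$ algorithm solves $\mathcal P$ with error probability at most $1/n^2$, then a $\DetLOCAL$ algorithm solves $\mathcal P$ in
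\[
(T+\rho)\cdot\log^{3/2}n\cdot2^{O(\sqrt{\log\log n})}
\]
rounds.
\end{theorem}

The proof has three parts.
\begin{description}
\item[Sparse repairs are easy.]
After the error probability has been amplified, failures can be repaired by rewriting the random bits in a union of balls, provided that each neighborhood is rewritten by few balls. This part (Section~\ref{sec:repair}) combines the tables of~\cite{BLS} with the amplification of Flin, Ghaffari, Halld\'orsson, Maus, and Nolin~\cite{FGHMN}.
\item[Thin sets have sparse repairs.]
Informally, a set is thin if every ball of radius about $\sqrt{\log n}$ contains $2^{O(\sqrt{\log n})}$ of its elements. We cover a thin set by suitable balls in $\log^{3/2+o(1)}n$ rounds (Section~\ref{sec:cover}).
\item[Failures can be made thin.]
This is the main new step (Section~\ref{sec:thin}). Where failures are dense, a few balls cover many of them. Rewriting these balls has a short description, so it should create few new failures. The difficulty is that earlier rewrites, with much longer descriptions, may have left many events on the verge of failing. We let overlapping regions of the graph identify such events and vote on which ones to rewrite next. After about $\sqrt{\log n}$ stages, only a thin set remains.
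\end{description}
Theorem~\ref{thm:main} is not known to be tight: the optimal exponent of $\log n$ now lies between $1$ and $3/2$. The theorem also does not give a faster network decomposition.

\section{Preliminaries}

\paragraph{Graph Notation.}
We write $B(v,r)$ and $B(S,r)$ for the sets of vertices within distance $r$ of a vertex $v$ or a set $S$. The graph $G^t$ joins vertices at distance at most $t$. A set is \emph{$t$-separated} if its pairwise distances exceed $t$. Logarithms are binary, $n$ is sufficiently large, and
\[
L=2^{(\log\log n)^3}.
\]
All algorithms below are deterministic.

\paragraph{Locally Checkable Problems.}
A problem is locally checkable with radius $\rho$ if an output is legal exactly when every vertex accepts it, and acceptance at $v$ depends only on the instance and the outputs in $B(v,\rho)$. Degrees and label sets need not be bounded.

An \emph{instance} consists of the graph, IDs, port numbers, and inputs. Fix an integer $N=\poly(n)$, with $N\ge n$, such that IDs lie in $[N]$ and there are at most $2^N$ instances. We consider only instances on which the given randomized algorithm meets its error bound. Everything computed by a deterministic algorithm is a function of the instance, so it takes at most $2^N$ values.

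\paragraph{Event Systems.}
Give each vertex an independent uniform variable from a finite set $\Omega$ that depends only on $n$. A \emph{$(t,p)$-system} specifies, for each instance and vertex $v$, an event $A_v$ known to $v$. This event depends only on the variables in $B(v,t)$ and has probability at most $p$. To \emph{solve} the system is to choose values so that no $A_v$ occurs. A $(t,p)$-system on $G$ is a $(1,p)$-system on $G^t$, and one round on $G^t$ costs $t$ rounds on $G$.

For $x\in\Omega^V$ and $Z\subseteq V$, let $P_v(x,Z)$ be the probability of $A_v$ when the variables in $Z$ are resampled and the others keep their values from $x$.

\paragraph{Ruling Sets and Defective Colorings.}
We use two results as black boxes.

\begin{theorem}[\cite{GG}]\label{thm:ruling}
In $\Ot(\log n)$ rounds one can compute an independent set such that every vertex is within distance $O(\log\log n)$ of it.
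\end{theorem}

Apply this to $G^4[D]$, for a given $D\subseteq V$. We obtain a $4$-separated set $C\subseteq D$ with $D\subseteq B(C,\beta)$, where $\beta=O(\log\log n)$ is a fixed integer. We call $C$ a \emph{ruling set of $D$}.

\begin{theorem}[\cite{KS}]\label{thm:defective}
For every constant $\delta>0$ and every graph with nonnegative edge weights, one can compute in $O(\log^*n)$ rounds an $O(1)$-coloring whose monochromatic edges carry at most a $\delta$ fraction of the total weight.
\end{theorem}

\paragraph{Candidate Tables.}
The next lemma is the table argument of Brandt, Latypov, and Schneider~\cite{BLS}, stated in the form we need.

\begin{lemma}\label{lem:tables}
Suppose that each instance determines a set $Z\subseteq V$, an owner $\own(z)\in B(z,R)$ known to each $z\in Z$, and at most $N^2$ tests. A test is an event that depends on the values in a nonempty set $Z'\subseteq Z$, and it is known to a vertex within distance $R$ of all of $Z'$. If every test has probability at most $N^{-5|\own(Z')|}$, then values on $Z$ avoiding all tests can be computed in $O(R)$ rounds.
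\end{lemma}

\begin{proof}
Draw independent uniform entries $Y(i,a,j)\in\Omega$ for $i,j\in[N]$ and $a\in[N^4]$. If an owner $u$ selects the index $a$, each vertex $z$ that it owns takes the value $Y(\ID(u),a,\ID(z))$.

Consider a test with $s\ge1$ owners. A selection of one index per owner is \emph{bad} if it makes the test occur. Two selections are \emph{disjoint} if they differ at every owner. Pairwise disjoint selections use independent entries. Hence the probability that there are $N$ pairwise disjoint bad selections is at most $(N^{4s}N^{-5s})^N\le N^{-N}$. There are at most $2^NN^2$ tests over all instances. So, for some table $Y$, no test has $N$ pairwise disjoint bad selections. All vertices find the first such table by exhaustive search.

The vertex holding a test chooses a maximal family of pairwise disjoint bad selections, and tells each owner to discard the indices it uses in that family. An owner discards at most $N^3$ indices in total, and selects any remaining one. For each test, the resulting selection is disjoint from every member of the maximal family, so it is not bad.
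\end{proof}

\paragraph{Sampling.}
The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:sample}
Let $L\le\ell\le n$. Let $\mathcal S$ be a family of at most $2n$ vertex sets, each of size at least $\ell$ and each known to a vertex within distance $R$ of all its elements. Say that $Y\subseteq V$ \emph{serves} $S$ if $1\le|S\cap Y|\le\ell^{-1/70}|S|$.
\begin{enumerate}
\item[(a)] In $R\cdot\Ot(\log n)$ rounds one can find a set $Y$ serving every $S\in\mathcal S$.
\item[(b)] In $O(R\log\ell\,\log^*n)$ rounds one can find a set $Y$ serving all but $\ell^{-1/70}|\mathcal S|$ of them.
\end{enumerate}
\end{lemma}

\section{Repair and Amplification}\label{sec:repair}

A \emph{$(k,r)$-patch} consists of a union $Z$ of balls, with distinct centers and radii at most $r$, and an owner for each $z\in Z$. The owner $\own(z)$ is the center of one of these balls that contains $z$, and we require
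\[
|\own(Z\cap B(v,1))|\le k\qquad\text{for all }v\in V.
\]
The patch \emph{covers} $v$ if $B(v,1)\subseteq Z$.

Consider a $(1,N^{-\lambda})$-system with $\lambda\ge16$. Set $k=\lfloor\lambda/16\rfloor$ and fix $r\ge1$. Following~\cite{FGHMN}, call $v$ \emph{dangerous} for $x$ if $P_v(x,Z)>N^{-5k}$ for some union $Z$ of at most $k$ balls of radius at most $r$.

\begin{lemma}\label{lem:repair}
The events ``$v$ is dangerous'' form a $(1,N^{-\lambda/2})$-system, which can be constructed in $O(r)$ rounds. Given $x$ and a $(k,r)$-patch covering every vertex that is dangerous for $x$, the original system can be solved in $O(r)$ rounds.
\end{lemma}

\begin{proof}
There are at most $(n^2+1)^k\le N^{3k}$ choices of $Z$. For each, $P_v(x,Z)$ depends only on $x$ restricted to $B(v,1)$, and its mean is at most $N^{-\lambda}$. By Markov's inequality, $v$ is dangerous with probability at most $N^{8k-\lambda}\le N^{-\lambda/2}$. In $O(r)$ rounds, $v$ learns how every ball of radius at most $r$ meets $B(v,1)$.

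Now let $Z$ be the patch. We claim that $P_v(x,Z)\le N^{-5k}$ for every $v$. If $v$ is covered, this probability is at most $N^{-\lambda}$. Otherwise $v$ is not dangerous, and on $B(v,1)$ the set $Z$ agrees with the union of the balls of at most $k$ owners. This proves the claim.

If $B(v,1)$ misses $Z$, then $P_v(x,Z)\in\{0,1\}$, so it is $0$. Every other event is a test with at most $k$ owners. Lemma~\ref{lem:tables} rewrites $Z$ so as to avoid them all.
\end{proof}

\begin{lemma}\label{lem:amplify}
For some $t=2^{O((\log\log\log n)^2)}$, solving a $(1,n^{-2})$-system reduces to solving a $(t,N^{-64L^2})$-system, at an additive cost of $t\cdot\Ot(\log n)$ rounds.
\end{lemma}

\begin{proof}
We first run a constant number $q$ of resampling steps, as in Moser and Tardos~\cite{MT}. Each vertex holds $q+1$ independent samples and starts with the first. In each step, $v$ \emph{acts} if $A_v$ occurs and $v$ has the smallest ID among such vertices in $B(v,2)$. When $v$ acts, every vertex in $B(v,1)$ advances to its next sample.

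If an event occurs at the end, the sets $I_1,\dots,I_q$ of acting vertices are all nonempty. These sets determine the samples on which each acting event occurred, and no sample is used twice. A given sequence therefore has probability at most $\prod_i n^{-2|I_i|}$. Summing over sequences gives
\[
\big((1+n^{-2})^n-1\big)^q\le(2/n)^q\le N^{-128}
\]
for a suitable constant $q$. Thus the events ``$A_v$ occurs at the end'' form an $(O(1),N^{-128})$-system. Solving it solves the original system.

Next we use the squaring step of~\cite{FGHMN}. Given a $(1,N^{-\lambda})$-system with $\lambda\ge128$, define dangerous vertices using $r=\beta+1$. Let $F_v$ be the event that $B(v,\beta+2)$ contains a $2$-separated set of $k+1$ dangerous vertices. Such vertices are dangerous independently, so
\[
\Pr[F_v]\le N^{(1-\lambda/2)(k+1)}\le N^{-\lambda^2/64}.
\]
The events $F_v$ form a $(\beta+3,N^{-\lambda^2/64})$-system. Given a solution $x$ of it, compute a ruling set $C$ of the dangerous vertices. Each ball $B(v,\beta+2)$ contains at most $k$ elements of $C$. Hence the balls $B(c,\beta+1)$, $c\in C$, with nearest centers as owners, form a $(k,r)$-patch covering the dangerous vertices. Lemma~\ref{lem:repair} now solves the given system.

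Each squaring step costs $\Ot(\log n)$ rounds and replaces the current graph by its $(\beta+3)$rd power. After $i$ steps the exponent is $64\cdot2^{2^i}$. It reaches $64L^2$ for some $i=O(\log\log\log n)$.
\end{proof}

\section{Covering a Thin Set}\label{sec:cover}

A set $C$ is \emph{$(g,r)$-thin} if every ball of radius $r$ contains at most $g$ of its elements. We cover such a set using shifted distances, as in Miller, Peng, and Xu~\cite{MPX}. The shifts come from repeated subsampling, in the style of Baswana and Sen~\cite{BS}.

\begin{theorem}\label{thm:cover}
For $4\le g\le n$ there is a radius $r(g)=\log g\cdot2^{O(\sqrt{\log\log n})}$ with the following property. Given a $(g,r(g))$-thin set $C$, an $(L^2,r(g))$-patch covering every vertex of $B(C,\beta)$ can be computed in $\log g\cdot\log n\cdot2^{O(\sqrt{\log\log n})}$ rounds.
\end{theorem}

\begin{proof}
Set $q=2^{\lceil\sqrt{\log\log n}\rceil}$, $J=140q$, and $I=\lceil\log_q\log g\rceil$. For $0\le i\le I$, let
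\[
\ell_i=\max\{g^{1/q^i},L\},\qquad w_i=2(3J+1)^{I-i}.
\]
Then $\ell_I=L$, $w_I=2$, and $\ell_{i-1}\le\ell_i^q$. Define $r=r(g)=3w_0+\beta+2$. Since $I=O(\sqrt{\log\log n})$ and $q^I\le q\log g$, this radius has the stated size.

Each $c\in C$ has a shift $s(c)$, initially $0$, which only increases and never exceeds $w_0$. The \emph{score} of $c$ at $v$ is $s(c)-\dist(c,v)$. Let $\Top_w(v)$ be the set of centers whose score at $v$ is within $w$ of the maximum.

We consider only vertices $v\in B(C,w_0+\beta+2)$. For them the maximum score is at least $-(w_0+\beta+2)$, so $\Top_{w_0}(v)\subseteq B(v,r)$ at all times. Phase $i$ establishes
\begin{equation}\label{eq:top}
|\Top_{w_i}(v)|\le\ell_i^2 .
\end{equation}
For $i=0$ this follows from thinness.

\paragraph{Phase $i$.}
Let $P(v)$ be the set $\Top_{w_{i-1}}(v)$ at the start of the phase, and let $C_0=C$. For $j=1,\dots,J$, form the sets
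\[
P(v)\cap C_{j-1}\qquad\text{and}\qquad Q_j(v)=\Top_{w_i}(v)\cap C_{j-1},
\]
using the current shifts for $Q_j(v)$. Apply Lemma~\ref{lem:sample}(a), with $\ell=\ell_i$, to those sets of size at least $\ell_i$. Put $C_j=Y\cap C_{j-1}$, and increase the shift of each center in $C_j$ by $3w_i$.

A shift grows by at most $3Jw_i=w_{i-1}-w_i$ during the phase. Thus shifts stay below $w_0$, and at the end of the phase $\Top_{w_i}(v)\subseteq P(v)$.

\paragraph{Analysis.}
Suppose that $c\in C_{j-1}\setminus C_j$ belongs to $\Top_{w_i}(v)$ at the end of the phase. Its score is constant from step $j$ on, and the maximum never decreases. Hence $c\in Q_j(v)$. If $|Q_j(v)|\ge\ell_i$, some member of $Q_j(v)$ is raised in step $j$. That member then beats $c$ by at least $2w_i$, a contradiction. So each $j$ contributes fewer than $\ell_i$ such centers.

Also $|P(v)\cap C_J|<\ell_i$. Otherwise $P(v)\cap C_{j-1}$ was served in every step, leaving at most $\ell_{i-1}^2\ell_i^{-J/70}\le1$ elements. Altogether $|\Top_{w_i}(v)|\le(J+1)\ell_i\le\ell_i^2$, which proves~\eqref{eq:top}.

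After phase $I$, let $Z=\bigcup_{c\in C}B(c,s(c)+\beta+1)$. This covers $B(C,\beta)$. Let each $z\in Z$ be owned by a center of maximum score at $z$; the ball of that center contains $z$. If $B(v,1)$ meets $Z$, then $v\in B(C,w_0+\beta+2)$, and every owner of a vertex in $B(v,1)$ lies in $\Top_2(v)$. By~\eqref{eq:top} there are at most $L^2$ of them. The running time is $IJr\cdot\Ot(\log n)$.
\end{proof}

\section{Making the Failures Thin}\label{sec:thin}

In this section, set
\[
m=\lceil\sqrt{\log n}\,\rceil+1,\qquad d=2^{750m}.
\]

\begin{theorem}\label{thm:thin}
Given a $(1,N^{-11m})$-system and an integer $r\ge1$, one can compute in $\Ot(\log^{3/2}n+r\log n)$ rounds an assignment $x$ and an $(md,r)$-thin set $C$ such that $v\in B(C,\beta)$ whenever $A_v$ occurs at $x$.
\end{theorem}

\subsection{Grouping and windows}

The first lemma covers the dense part of a set by few balls.

\begin{lemma}\label{lem:group}
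Given $C\subseteq V$, call $c\in C$ \emph{heavy} if $|B(c,2r)\cap C|\ge d$, and \emph{light} otherwise. In $O(rm\log^*n)$ rounds one can find a set $U$ with $|U|\le2^{-5m}|C|$ such that every heavy element lies in $B(U,2r)$.
\end{lemma}

\begin{proof}
Let $\gamma=1/140$. Each heavy $c$ chooses a set $S_c\subseteq B(c,2r)\cap C$ of size $d$. An element is \emph{popular} if it belongs to $S_c$ for at least $d^{1-\gamma}$ choices of $c$. Let $S'_c$ be the popular part of $S_c$. Unpopular elements account for at most $|C|d^{1-\gamma}$ incidences. Hence $|S'_c|<d/2$ for at most $2|C|d^{-\gamma}$ choices of $c$.

Apply Lemma~\ref{lem:sample}(b), with $\ell=d/2$, to all the sets $S_c$ and to those $S'_c$ of size at least $d/2$. Since $\ell^{-1/70}\le2d^{-2\gamma}$, at most $4|C|d^{-2\gamma}$ sets are not served. Consequently
\[
\sum_c|S_c\cap Y|\le6|C|d^{1-2\gamma},
\]
and $Y$ has at most $6|C|d^{-\gamma}$ popular elements. Let $U$ consist of these elements, together with all heavy $c$ for which $S'_c\cap Y=\emptyset$. Then $|U|\le12|C|d^{-\gamma}\le|C|d^{-1/150}=2^{-5m}|C|$.
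\end{proof}

The second lemma constructs a fractional partition into regions of small radius. Averaging over such regions is a standard device for local linear programming~\cite{KMW}. We never round this partition.

\begin{lemma}\label{lem:windows}
For every integer $R\ge1$, one can compute in $O(Rm)$ rounds at most $n^2$ sets $W$, called \emph{windows}, with weights $\mu_W>0$. Each window is known to a \emph{leader} within distance $Rm$ of all its elements, and for every $v$,
\[
\sum_{W\ni v}\mu_W=1,\qquad\sum_{W\cap B(v,R)\ne\emptyset}\mu_W\le2^{2m+1}.
\]
\end{lemma}

\begin{proof}
Let $\kappa_c(v)=2^{-m\dist(c,v)/R}$ and $K(v)=\sum_c\kappa_c(v)\ge1$. Let $K'(v)$ be the same sum restricted to $c\in B(v,Rm)$. The omitted terms total at most $n2^{-m^2}\le1/2$, so $K'(v)\ge K(v)/2$.

Define $\varphi_c(v)=\kappa_c(v)/K'(v)$ for $c\in B(v,Rm)$, and $\varphi_c(v)=0$ otherwise. Then $\sum_c\varphi_c(v)=1$. Moving a distance of at most $R$ changes $\kappa_c$ and $K$ by factors of at most $2^m$. Therefore
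\[
\sum_c\max_{z\in B(v,R)}\varphi_c(z)\le\sum_c2^{2m+1}\frac{\kappa_c(v)}{K(v)}=2^{2m+1}.
\]
For each $c$, let $y_1<y_2<\cdots$ be the positive values of $\varphi_c$, and put $y_0=0$. Make $\{v:\varphi_c(v)\ge y_j\}$ a window with leader $c$ and weight $y_j-y_{j-1}$. The windows of $c$ meeting a set $S$ have total weight $\max_S\varphi_c$. Both assertions follow.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:thin}}

Set $h=2r+\beta+1$, and compute the windows for $R=h+1$. The same windows are used throughout. The algorithm has $m$ stages and produces assignments $x^0,x^1,\dots,x^m$, where $x^0$ is arbitrary. Each stage rewrites a union of balls of radius $h$. Define
\[
\theta_i=N^{10i-11m},\qquad\sigma_0=0,\qquad\sigma_i=2(\sigma_{i-1}+1).
\]
Thus $\Pr[A_v]\le\theta_0$, $\theta_m<1$, and $\sigma_i\le2^{m+1}$.

\paragraph{Scenarios.}
A scenario describes several possible future rewrites, which may share balls. Formally, a \emph{scenario} for a window $W$ consists of
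\begin{itemize}
\item a rooted tree whose non-root nodes are labeled by vertices of $B(W,h+1)$, and
\item a $2$-separated set of \emph{targets} in $W$, each attached to a node of the tree.
\end{itemize}
We write $s$ for the number of non-root nodes and $e$ for the number of targets. For a target $v$, let $Z(v)$ be the union of the radius-$h$ balls around the labels on the path from the root to its node. The target is \emph{$i$-exposed} if $P_v(x^i,Z(v))>\theta_i$.

Each window maintains a set $T_i(W)\subseteq W$ of \emph{trusted} vertices, with the following property.
\begin{description}
\item[Invariant $i$.] Every scenario whose targets lie in $T_i(W)$ and are all $i$-exposed has $e\le\sigma_is$.
\end{description}
Initially $T_0(W)=\emptyset$, so Invariant $0$ holds. Let $D_1=V$.

\begin{framed}
\noindent{\sf Stage $i$}, for $i=1,\dots,m$.
\begin{enumerate}
\item Compute a ruling set $C_i$ of $D_i$. Apply Lemma~\ref{lem:group} to $C_i$, obtaining $U_i$. Let $Z_i=B(U_i,h)$, and let each vertex of $Z_i$ be owned by a nearest element of $U_i$.
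\item Rewrite the values on $Z_i$ as in Claim~\ref{clm:rewrite}, obtaining $x^i$.
\item For each window $W$, its leader forms
\[
T_i^+(W)=T_{i-1}(W)\cup\{v\in W:B(v,1)\subseteq Z_i\}.
\]
It considers the scenarios with $e\ge\sigma_is$ whose targets lie in $T_i^+(W)$ and are all $i$-exposed. (The scenario with $s=e=0$ qualifies.) It chooses one with the most targets. Calling its target set $E_i(W)$, it sets
\[
T_i(W)=T_i^+(W)\setminus B(E_i(W),2).
\]
\item A window $W$ \emph{votes against} the vertices of $W\cap B(E_i(W),2)$. Let $D_{i+1}$ be the set of vertices against which windows of total weight at least $1/m$ vote in this stage.
\end{enumerate}
\end{framed}

The output is $x=x^m$, together with the set $C$ of all elements that were light in some $C_i$. In analyzing stage $i$, we write
\[
U_W=U_i\cap B(W,h+1),\qquad u_W=|U_W|.
\]
On $B(W,1)$ the set $Z_i$ agrees with $B(U_W,h)$, and all its owners there belong to $U_W$.

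\begin{claim}\label{clm:rewrite}
Assume Invariant $i-1$. In $O(hm)$ rounds, values on $Z_i$ can be chosen so that, for every $W$, every scenario whose targets lie in $T_i^+(W)$ and are all $i$-exposed has
\[
e\le\tfrac12\sigma_i(s+u_W).
\]
\end{claim}

\begin{proof}
Call a target $v$ \emph{fresh} if it is $i$-exposed although
\[
P_v(x^{i-1},Z_i\cup Z(v))\le\theta_{i-1}.
\]
Suppose first that the new values are random. The left side is then the mean of $P_v(x^i,Z(v))$. By Markov's inequality, a given target is fresh with probability at most $\theta_{i-1}/\theta_i=N^{-10}$. The targets of a fixed scenario are fresh independently, because they are $2$-separated.

For each window with $u_W\ge1$, introduce the following test: some scenario has exactly $e=s+u_W$ targets, all of them fresh. Here $s<e\le n$. A scenario is specified by a parent and a label for each non-root node, and by a vertex and a node for each target. For a given $e$ there are thus at most $n^{2s+2e}\le N^{4e}$ scenarios. The test has probability at most
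\[
\sum_{e\ge u_W}N^{4e}N^{-10e}\le N^{-5u_W}.
\]
It depends only on the values in $Z_i\cap B(W,1)$, which have at most $u_W$ owners. Lemma~\ref{lem:tables} therefore finds values avoiding all these tests. Now every scenario has at most $s+u_W$ fresh targets. This also holds when $u_W=0$, since then $Z_i$ misses $B(W,1)$ and no target is fresh.

Consider a scenario as in the claim, and a target $v$ that is not fresh. It satisfies
\[
P_v(x^{i-1},Z_i\cup Z(v))>\theta_{i-1}\ge\Pr[A_v].
\]
Hence $B(v,1)\not\subseteq Z_i$, so $v\in T_{i-1}(W)$. Create a new root followed by a path of $u_W$ nodes, labeled by the elements of $U_W$. Identify the old root with the end of this path, and delete the fresh targets. The new scenario has $s+u_W$ non-root nodes, and all its targets are $(i-1)$-exposed. By Invariant $i-1$, it has at most $\sigma_{i-1}(s+u_W)$ targets. Adding back the fresh targets gives $e\le(\sigma_{i-1}+1)(s+u_W)$.
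\end{proof}

\begin{claim}\label{clm:invariant}
Invariant $i$ holds after stage $i$, and $|E_i(W)|\le\sigma_iu_W$.
\end{claim}

\begin{proof}
We use induction on $i$. By Claim~\ref{clm:rewrite}, the scenario chosen in Step 3 satisfies
\[
\sigma_is\le e\le\tfrac12\sigma_i(s+u_W).
\]
Thus $s\le u_W$ and $e\le\sigma_iu_W$.

Suppose that another scenario violates Invariant $i$. It has at least one target, and all its targets are at distance greater than $2$ from $E_i(W)$. Identify the roots of the two scenarios. The result qualifies in Step 3 and has more targets than the chosen one, a contradiction.
\end{proof}

The bound on $|E_i(W)|$ involves only the balls of the current stage. This is what makes the sets $C_i$ keep shrinking.

\begin{claim}\label{clm:shrink}
$D_{m+1}=\emptyset$.
\end{claim}

\begin{proof}
Let $C_{m+1}$ be any ruling set of $D_{m+1}$. Since $C_{i+1}$ is $4$-separated, each element of $E_i(W)$ is within distance $2$ of at most one of its elements. Count the votes against $C_{i+1}$. By Claim~\ref{clm:invariant} and Lemmas~\ref{lem:windows} and~\ref{lem:group},
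\[
\frac{|C_{i+1}|}{m}\le\sum_W\mu_W|E_i(W)|\le2^{m+1}\sum_W\mu_Wu_W\le2^{3m+2}|U_i|\le2^{2-2m}|C_i|.
\]
Hence $|C_{i+1}|\le2^{-m}|C_i|$, and $|C_{m+1}|\le n2^{-m^2}<1$.
\end{proof}

\paragraph{Correctness.}
If a ball of radius $r$ contains a light element $c$ of $C_i$, it lies inside $B(c,2r)$. It therefore contains fewer than $d$ elements of $C_i$. Summing over the stages shows that $C$ is $(md,r)$-thin.

Let $v\notin B(C,\beta)$, and let $i$ be the last index with $v\in D_i$. By Claim~\ref{clm:shrink}, $i\le m$. Some element of $C_i$ is within distance $\beta$ of $v$, and it must be heavy. Hence $B(v,1)\subseteq Z_i$, and $v\in T_i^+(W)$ for every window $W$ containing $v$.

In each of the stages $i,\dots,m$, the windows voting against $v$ have weight less than $1/m$. The windows containing $v$ have total weight $1$. So some window $W\ni v$ votes against $v$ in none of these stages, and $v\in T_m(W)$.

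Consider the scenario with only a root and the single target $v$. It has $s=0$ and $e=1$, so by Invariant $m$ its target is not $m$-exposed. Thus $P_v(x^m,\emptyset)\le\theta_m<1$, which means that $A_v$ does not occur at $x^m$.

\paragraph{Runtime.}
Step 1 takes $\Ot(\log n+rm)$ rounds. A leader needs only information within distance $O(hm)$, so Steps 2--4 take $O(hm)$ rounds. The $m$ stages take $\Ot(\log^{3/2}n+r\log n)$ rounds in total. This proves Theorem~\ref{thm:thin}.\qed

\section{The Derandomization and Its Consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the random strings as variables, and let $A_v$ be the event that $v$ rejects the output of the randomized algorithm. After $O(T+\rho)$ rounds, these events form a $(1,n^{-2})$-system on $G^{T+\rho}$. By Lemma~\ref{lem:amplify}, it suffices to solve a $(1,N^{-64L^2})$-system on a graph whose rounds cost $(T+\rho)\cdot2^{O((\log\log\log n)^2)}$ rounds of $G$. We now work in that graph.

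Let $g=md$, so that $\log g=O(\sqrt{\log n})$. Let $r=r(g)$ be the radius from Theorem~\ref{thm:cover}. Define dangerous vertices using this $r$ and $\lambda=64L^2$; then $k\ge L^2$. By Lemma~\ref{lem:repair}, each vertex is dangerous with probability at most $N^{-32L^2}\le N^{-11m}$.

Apply Theorem~\ref{thm:thin} to the events ``$v$ is dangerous.'' We obtain an assignment $x$ and a $(g,r)$-thin set $C$ such that every dangerous vertex lies in $B(C,\beta)$. Theorem~\ref{thm:cover} gives a $(k,r)$-patch covering these vertices, and Lemma~\ref{lem:repair} solves the system. Each step takes at most $\log^{3/2}n\cdot2^{O(\sqrt{\log\log n})}$ rounds.

Finally, undo the reductions and run the randomized algorithm with the resulting strings. No vertex rejects.
\end{proof}

Let $\Det_{\mathcal P}(n)$ and $\Rand_{\mathcal P}(n)$ be the complexities of $\mathcal P$ on graphs with at most $n$ vertices, allowing error $1/n$ in the randomized case. Running a randomized algorithm with size parameter $n^2$ gives the following counterpart of the bound $\Det_{\mathcal P}(n)\le\Rand_{\mathcal P}(2^{n^2})$ from~\cite{CKP}.

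\begin{corollary}
Let $\mathcal P$ be locally checkable with constant radius and have inputs of $\poly(n)$ bits. If legality does not depend on $n$, then
\[
\Det_{\mathcal P}(n)\le\big(\Rand_{\mathcal P}(n^2)+1\big)\cdot\log^{3/2+o(1)}n.
\]
\end{corollary}

\begin{corollary}
The following problems can be solved in $\log^{3/2+o(1)}n$ rounds of $\DetLOCAL$, with no bound on the degree:
\begin{enumerate}
\item $\Delta$-coloring graphs of maximum degree $\Delta\ge3$ that contain no $K_{\Delta+1}$;
\item $(\deg+1)$-list coloring with colors from a range of size $\poly(n)$;
\item the variable Lov\'asz local lemma with dependency degree at most $D\ge2$ and event probabilities at most $p$, where $pD^{1000}<1$, for instances whose variables are uniform bit strings and whose descriptions have $\poly(n)$ bits.
\end{enumerate}
\end{corollary}

\begin{proof}
Each problem is locally checkable and is solved with high probability in $\poly(\log\log n)$ randomized rounds, by \cite{FHM}, \cite{HKNT}, and \cite{FGHMN}, respectively. Apply Theorem~\ref{thm:main}.
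\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:sample}}

One step of local rounding, in the sense of~\cite{FGGKR}, splits most sets evenly. We repeat this step with multiplicative weights, so that each set suffers few bad steps. Each vertex takes part in a small committee of steps, chosen so that few committees contain many bad steps. This use of committees comes from collective coin flipping; see~\cite{RZ}.

We omit a factor $O(R)$ from all running times. Fix constants
\[
\epsilon=1/20,\qquad 0<\epsilon_0<\epsilon\ \text{ with }\ (3\epsilon_0/\epsilon)^\epsilon\le2^{-12},\qquad F=2^{3/\epsilon_0},\qquad K=18F.
\]

\begin{claim}\label{clm:split}
Suppose we are given real vectors with nonnegative weights, each supported on a set of $\mathcal S$ and known to its holder. In $O(\log^*n)$ rounds one can find $\xi\in\{\pm1\}^V$ such that vectors carrying at least a $1-1/F$ fraction of the weight are \emph{balanced}, meaning
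\[
|\langle z,\xi\rangle|\le\|z\|_1/3+K\|z\|_\infty.
\]
\end{claim}

\begin{proof}
Vectors with $\|z\|_1\le K\|z\|_\infty$ are always balanced. Scale the others so that $\|z\|_1=1$, which gives $\|z\|_2^2\le1/K$. Let their weights be $w_z$, with sum $w$. Put $J_{uv}=\sum_zw_zz_uz_v$ for $u\ne v$, so that $\sum_{u\ne v}|J_{uv}|\le w$.

Apply Theorem~\ref{thm:defective} with edge weights $|J_{uv}|$ and $\delta=1/K$. Process the colors in order. Each $u$ chooses its sign so that $\sum_vJ_{uv}\xi_u\xi_v\le0$, where $v$ ranges over earlier colors. The diagonal terms and the monochromatic terms each contribute at most $w/K$, so
\[
\sum_zw_z\langle z,\xi\rangle^2\le2w/K=w/(9F).
\]
An unbalanced vector has $\langle z,\xi\rangle^2>1/9$, and the claim follows.
\end{proof}

A \emph{$(j,M)$-schedule} gives each vertex $j$ distinct \emph{slots} in $[M]$. It is \emph{$\eta$-robust} if, for every $S\in\mathcal S$ and every $H\subseteq[M]$ with $|H|\le\epsilon_0M$, at most $\eta|S|$ vertices of $S$ have $\epsilon j$ or more slots in $H$.

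\begin{claim}\label{clm:hash}
Suppose we have an $\eta$-robust $(j,M)$-schedule and an integer $1\le f\le j$ with $\ell\ge3KM\cdot3^f$. In $O(M\log^*n)$ rounds the vertices can choose strings in $\{\pm1\}^j$ such that all but $2^{1-M}|\mathcal S|$ sets $S$ have the following properties.
\begin{enumerate}
\item[(i)] Each string is chosen by at most $\big(\eta+2(2/3)^{\min\{f,(1-\epsilon)j\}}\big)|S|$ vertices of $S$.
\item[(ii)] If $f=j$ and $\eta\le3^{-j}/4$, some vertex of $S$ chooses a string with fewer than $\epsilon j$ minus signs.
\end{enumerate}
\end{claim}

\begin{proof}
At time $t\in[M]$, each vertex whose $i$th slot is $t$ chooses the $i$th sign of its string. Introduce a \emph{monitor} $(S,y,\omega)$ for every $S\in\mathcal S$, $y\in\{\pm1\}^j$, and $\omega\in\{3/2,3\}$. A monitor gives each vertex of $S$ a mass, initially $1$, and declares some times \emph{spoiled}. For this monitor, $u\in S$ is \emph{active} at time $t$ if $t$ is a slot of $u$ and fewer than $f$ earlier slots of $u$ were unspoiled.

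At time $t$, the monitor forms a vector $z$. If $u$ is active in its $i$th slot, $z_u$ is $y_i$ times the mass of $u$. Otherwise $z_u=0$. The vector has weight $F^b$, where $b$ is the number of times spoiled so far. The signs are chosen by Claim~\ref{clm:split}. If $z$ is unbalanced, the time is spoiled and the masses stay unchanged. Otherwise, the mass of each active vertex is multiplied by $\omega$ if its new sign agrees with $y$, and by $0$ if it does not.

The total weight of the monitors starts at $2^{j+1}|\mathcal S|$ and at most doubles at each time. A monitor with more than $\epsilon_0M$ spoiled times ends with weight above $2^{3M}$. There are therefore at most $2^{j+1-2M}|\mathcal S|\le2^{1-M}|\mathcal S|$ such monitors. Fix a set $S$ that has none.

Masses never exceed $3^f$. At an unspoiled time with total active mass $A$, the agreeing mass lies between $A/3-K3^f/2$ and $2A/3+K3^f/2$. Summing over all times and using $|S|\ge3KM\cdot3^f$, the final total mass is at most $3|S|/2$ when $\omega=3/2$, and at least $|S|/2$ when $\omega=3$.

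For each monitor of $S$, at most $\eta|S|$ vertices have $\epsilon j$ or more spoiled slots. Call these vertices exceptional.

For (i), use the monitor $(S,y,3/2)$. Every nonexceptional vertex choosing $y$ has final mass at least $(3/2)^{\min\{f,(1-\epsilon)j\}}$, which gives the bound.

For (ii), use the monitor with $\omega=3$ and the all-plus string. Exceptional vertices have total mass at most $\eta3^j|S|\le|S|/4$. So some nonexceptional vertex has positive mass. Since $f=j$, it was active in every slot, and it chose plus in every unspoiled one.
\end{proof}

A coloring is \emph{$\pi$-spread} if each color class contains at most $\pi|S|$ elements of each $S\in\mathcal S$.

\begin{claim}\label{clm:schedule}
If $j$ divides $M$, a $\pi$-spread coloring with a known palette of at most $2^{10j}$ colors yields an $M\pi$-robust $(j,M)$-schedule without communication.
\end{claim}

\begin{proof}
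Divide $[M]$ into $j$ equal blocks. Give each color an independent uniform slot in each block. Fix $H$ with $|H|\le\epsilon_0M$. A color has at most $\epsilon_0j$ slots in $H$ in expectation. By the Chernoff bound, it has $\epsilon j$ or more with probability at most $(3\epsilon_0/\epsilon)^{\epsilon j}\le2^{-12j}$. The probability that $M$ colors do so is at most $(2^{10j}2^{-12j})^M\le4^{-M}$.

There are at most $2^M$ sets $H$. So, for some choice of slots, every $H$ has fewer than $M$ such colors. All vertices find the first such choice and use the slots of their own color.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Let $j_0=\lfloor(\log\ell)/16\rfloor$. Suppose we have a $(3^{-j_0}/4)$-robust $(j_0,M)$-schedule with $M=O(\log n)$. Apply Claim~\ref{clm:hash} with $f=j=j_0$; its size condition holds because $\ell\ge L$. Let $Y$ consist of the vertices with fewer than $\epsilon j_0$ minus signs.

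There are at most $2^{0.29j_0}$ such strings, and $(2/3)^{0.95}<2^{-0.55}$. Every set satisfying (i) and (ii) therefore has
\[
1\le|S\cap Y|\le3\cdot2^{-0.26j_0}|S|\le\ell^{-1/70}|S|.
\]
It remains to supply the schedule.

For part (b), take $M=j_0$ and give every vertex all the slots. This schedule is $0$-robust, because $\epsilon_0<\epsilon$. The fraction of sets not served is at most $2^{1-j_0}\le\ell^{-1/70}$.

For part (a), we use several string lengths $j\le\log N$. For each, take $M$ to be a multiple of $j$ between $3\log N$ and $4\log N$. Then $2^{1-M}|\mathcal S|<1$, so Claim~\ref{clm:hash} holds for every set.

The IDs form a $(1/\ell)$-spread coloring with $N$ colors. We shrink this palette repeatedly. Put $f=\lfloor(\log\ell)/4\rfloor$; then $3^f\le\ell^{0.4}$, so the size condition holds. Given a $\pi$-spread coloring with $Q$ colors, let $j=\max\{2f,\lceil(\log Q)/2\rceil\}$. Claims~\ref{clm:schedule} and~\ref{clm:hash}(i) produce a $\pi'$-spread coloring with $2^j$ colors, where
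\[
\pi'=M\pi+2(2/3)^f\le M\pi+\ell^{-0.14}.
\]
After $O(\log\log n)$ repetitions, the palette has size $2^{2f}\le\sqrt\ell\le2^{10j_0}$. Since $\ell\ge L$, we then have
\[
\pi\le2^{O((\log\log n)^2)}\ell^{-0.14}\le\ell^{-1/8}.
\]
Finally, $3^{j_0}\le\ell^{0.1}$, so $M\ell^{-1/8}\le3^{-j_0}/4$. Claim~\ref{clm:schedule} gives the required schedule. The total time is $O(\log n\,\log\log n\,\log^*n)$.
\end{proof}

\end{document}
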